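\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Claim}{Claim}
\newtheorem{Q}{Question}

\newcommand{\ZF}{\ensuremath{\mathsf{ZF}}}
\newcommand{\DC}{\ensuremath{\mathsf{DC}}}
\newcommand{\AD}{\ensuremath{\mathsf{AD}}}
\newcommand{\ADR}{\ensuremath{\mathsf{AD}_{\mathbb{R}}}}
\newcommand{\TD}{\ensuremath{\mathsf{TD}}}
\newcommand{\sTD}{\ensuremath{\mathsf{sTD}}}
\newcommand{\Unif}{\ensuremath{\mathsf{Unif}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Seq}{\mathbb{S}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\lh}{\mathrm{lh}}
\newcommand{\uh}{{\upharpoonright}}

\begin{document}

\title[$\ADR$ and $\TD$]{The Axiom of Real Determinacy and the Axiom of Turing Determinacy}
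\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove in $\ZF$+$\DC$ that the Axiom of Real Determinacy $\ADR$ holds if and only if Turing determinacy holds and every relation on the reals can be uniformized. Thus the conjecture that Turing determinacy implies $\AD$ is true in the presence of $\DC$ and uniformization. Without uniformization, we prove in $\ZF$+$\DC_\R$ that Turing determinacy implies strong Turing determinacy.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the relationship between the Axiom of Real Determinacy $\ADR$ and two of its most basic consequences. The first is the Axiom of Turing Determinacy $\TD$, which says that every set of Turing degrees contains a cone or is disjoint from one. The second is the axiom $\Unif$, which says that every relation on the reals is uniformized by a function.

In 1968, Martin~\cite{Martin68} derived $\TD$ from the Axiom of Determinacy $\AD$. The converse has been an open problem for more than fifty years, and it is conjectured to be true (see \cite{Woodin}). Woodin proved it in $\mathrm{L}(\R)$, and he showed in \cite{Woodin} that $\TD$ implies the determinacy of all Suslin sets. Concerning arbitrary sets of reals, Sami~\cite{Sami} derived the Continuum Hypothesis from $\TD$, and Peng and Yu~\cite{PY} derived countable choice for sets of reals.

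For Blackwell determinacy, another weakening of $\AD$, Ikegami and Woodin~\cite{IW} solved the corresponding problem at the level of real games: in $\ZF$+$\DC$, the Axiom of Real Blackwell Determinacy implies $\ADR$. That axiom yields $\Unif$, and their proof proceeds from $\Unif$ to the statement that every set of reals is Suslin.

We solve the problem for Turing determinacy at the same level:

\begin{Thm}[Theorem~\ref{final}]\label{main}
In $\ZF$+$\DC$, the axiom $\ADR$ is equivalent to $\TD$+$\Unif$. In particular, $\TD$ and $\AD$ are equivalent in $\ZF$+$\DC$+$\Unif$.
\end{Thm}

So, under $\DC$, all real games are determined as soon as the Turing-invariant integer games and the real games of length two are determined. We do not settle the conjecture in the absence of $\Unif$.

Martin's argument gives more than $\TD$. It shows that every set of reals which is cofinal in the Turing degrees contains all branches of some pointed perfect tree. This statement is called \emph{strong Turing determinacy}, $\sTD$. It was considered by Woodin and studied by Peng, Wu, and Yu~\cite{PWY}. The first step towards Theorem~\ref{main} does not use $\Unif$:

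\begin{Thm}[Theorem~\ref{sTD}]\label{second}
In $\ZF$+$\DC_\R$, the axioms $\TD$ and $\sTD$ are equivalent.
\end{Thm}

The passage from $\Unif$ to Suslin representations in \cite{IW}, like the one under $\AD$ in \cite{Larson}, needs the determinacy of a game of Becker~\cite{Becker}, whose payoff is not Turing invariant. We argue by counting instead. We show that a boldface pointclass closed under countable intersections either is a surjective image of $\R$ or contains every set of reals. We then rule out the first alternative for the Suslin sets, and finally for a pointclass of determined sets given by towers of measures. The only games whose determinacy we use in deriving $\AD$ are closed games. We use neither inner model theory nor the main theorem of \cite{Woodin}.

In \S\,\ref{sec:prelim}, we fix notation and recall standard facts. In \S\,\ref{sec:pointed}, we prove Theorem~\ref{second}. In \S\,\ref{sec:coding} and \S\,\ref{sec:wadge}, we derive versions of the Coding Lemma and of Wadge's Lemma from $\TD$+$\Unif$. In \S\,\ref{sec:measure}, we construct an ordinal definable fine normal measure on $\wp_{\omega_1}(\theta)$ for each infinite $\theta<\Theta$. In \S\,\ref{sec:suslin}, we show that every set of reals is Suslin. In \S\,\ref{sec:equiv}, we prove Theorem~\ref{main}. We end with some questions.

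\section{Preliminaries}\label{sec:prelim}

Our base theory is $\ZF$+$\DC$, except in \S\,\ref{sec:pointed}, where $\ZF$+$\DC_\R$ suffices. We write $\R$ for $2^\omega$. We identify $\R^\omega$ with $\R$ by a recursive homeomorphism which sends the sequence of zero reals to the zero real. We also need $\R^\omega$ with the product of the \emph{discrete} topologies, and we denote this space by $\Seq$.

A set is \emph{small} if it is empty or a surjective image of $\R$. Subsets, countable unions, and countable products of small sets are small, and $\Theta$ is the least ordinal which is not small. A \emph{measure} is a countably complete ultrafilter, possibly principal.

A \emph{boldface pointclass} is a collection of sets of reals closed under continuous preimages. A set of reals is \emph{Suslin} if it equals $\mathrm{p}[T]$ for a tree $T$ on $2\times\kappa$ for some ordinal $\kappa$, i.e., if it is the projection of a closed subset of $\R\times\kappa^\omega$. One can take $\kappa<\Theta$ by keeping only the ordinals which occur on leftmost branches. The Suslin sets form a boldface pointclass closed under countable intersections \cite[2B.2]{Moschovakis}.

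A closed game on a well-orderable set is determined. If the closed player wins and his moves come from a well-ordered set, then his \emph{canonical} winning strategy is to make the least move after which his opponent has no winning strategy.

\subsection{Category}

We use the following form of the Kuratowski--Ulam theorem: if $Y$ is Polish and $V\subseteq\R\times Y$ is dense open, then the section $V_c$ is dense for comeager many $c$. Also, for every comeager $G\subseteq\R$ there are a real $c_0$ and a partition of $\omega$ into finite intervals such that $G$ contains every real which agrees with $c_0$ on infinitely many of the intervals \cite[\S\,5]{Blass}.

\begin{Thm}[Folklore]\label{folk}
Assume that all sets of reals have the Baire property. Then so do all subsets of Polish spaces, every function from a Polish space to $\R$ is continuous on a comeager set, and every well-ordered union of meager sets of reals is meager.
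\end{Thm}

\begin{proof}
Every Polish space has a dense $\mathrm{G}_\delta$ subset which is the sum of a countable discrete space and at most one copy of $\omega^\omega$. This gives the first statement. For the others, see \cite[8.38, 8.41, 8.49]{Kechris}.
\end{proof}

An \emph{ordinal map} is a function $\pi\colon\R\to\lambda^D$, where $\lambda$ is an ordinal, $D$ is well-orderable, and $\lambda^D$ carries the product of the discrete topologies. Functions from $\R$ to $\R$, to an ordinal, or to the power set of a well-orderable set are ordinal maps. A countable sequence of ordinal maps can be combined into one.

\begin{Lem}\label{ordinal map}
If all sets of reals have the Baire property, then every ordinal map is continuous on a comeager set.
\end{Lem}

\begin{proof}
For $\delta\in D$ and $\beta<\lambda$, the set $\{y\mid\pi(y)(\delta)=\beta\}$ differs by a meager set from the union of the basic open sets in which it is comeager. Remove the union of these meager sets, which is meager by Theorem~\ref{folk}.
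\end{proof}

\subsection{Turing degrees and pointed trees}

Let $(\Phi_i\mid i<\omega)$ be a standard list of the $\{0,1\}$-valued Turing functionals. Let $\{i\}(x)$ be $\Phi_i^x$ if this is total, and the zero real otherwise. If $F\colon\R\to\R$ is recursive and fixes the zero real, then from $i$ and an index for $F$ one can compute an $i'$ with $F\circ\{i\}=\{i'\}$. The \emph{trace} of $A\subseteq\R$ at $x$ is
\[
\tr_A(x)=\{i\mid\{i\}(x)\in A\}.
\]

The \emph{cone} with base $z$ is $\{x\mid z\le_T x\}$. A set of reals is \emph{cofinal} if it meets every cone. If a countable union is cofinal, then so is one of its terms. Under $\TD$, the cones generate a measure on the Turing degrees, so a Turing-invariant function into $\omega^\omega$ is constant on a cone.

A perfect tree $P\subseteq2^{<\omega}$ is \emph{pointed} if each of its branches computes $P$.

\begin{Lem}[Martin]\label{pointed}
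Let $P$ be pointed.
\begin{enumerate}
\item If $Q\subseteq P$ is perfect and $Q\le_TP$, then $Q$ is pointed and $Q\equiv_TP$.
\item For every real $z$ there is a pointed $Q\subseteq P$ with $Q\equiv_TP\oplus z$.
\item If $G$ is $\Pi^0_2(P)$ and $G\cap[P]$ is dense in $[P]$, then there is a pointed $Q\subseteq P$ with $Q\equiv_TP$ and $[Q]\subseteq G$.
\end{enumerate}
\end{Lem}

\begin{proof}
For (1), every branch of $Q$ computes $P$, and $Q$ computes its leftmost branch. For (2), keep the branches which turn in direction $z(n)$ at the $2n$th splitting. For (3), build a splitting subtree recursively in $P$ which enters the $n$th open set defining $G$ at its $n$th splitting level, and apply (1).
\end{proof}

\section{$\TD$ and pointed trees}\label{sec:pointed}

In this section, we work in $\ZF$+$\DC_\R$+$\TD$ and prove $\sTD$. The proof is a category argument, so we need the Baire property first. Woodin obtained it from $\sTD$ (see \cite{PWY}), which we cannot yet use. The labeling in Claim~\ref{generic map} is the coloring of finite sets of Kechris and Miller~\cite{KM}, and the last step of the proof is Oxtoby's argument for products of Baire spaces~\cite{Oxtoby}.

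\begin{Lem}\label{BP}
Every set of reals has the Baire property.
\end{Lem}

\begin{proof}
We begin by attaching a family of mutually generic reals to each degree.

\begin{Claim}\label{generic map}
There is a Borel function $g\colon\R\to\R$ such that for every Turing degree $d$:
\begin{enumerate}
\item $g[d]$ is dense in $\R$, and
\item if $y_0,\dots,y_{k-1}\in d$ are distinct, then $(g(y_0),\dots,g(y_{k-1}))$ lies in every dense $\Sigma^0_1(y_0)$ subset of $\R^k$.
\end{enumerate}
\end{Claim}

\begin{proof}[Proof of Claim~\ref{generic map}]
A \emph{requirement} consists of distinct Turing equivalent reals $y_0,\dots,y_{k-1}$ and an index $e$ of a dense $\Sigma^0_1(y_0)$ set $V\subseteq\R^k$. Its \emph{label} records $k$, $e$, the least index computing $y_j$ from $y_i$ for each $i,j$, and the strings $y_i\uh m$ for the least $m$ which makes them distinct. If two requirements with the same label share a real, then it has the same position in both, and so the requirements are equal. Enumerate the labels as $(\ell_n\mid n<\omega)$ and the binary strings as $(s_n\mid n<\omega)$.

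Put $g_0(y)=s_n$ if $y$ begins with $0^n1$, and $g_0(y)=\emptyset$ if $y$ is the zero real. Suppose that $g_n$ is defined. For each requirement with label $\ell_n$, take the least tuple of strings $t_i\supsetneq g_n(y_i)$ with $\prod_{i<k}[t_i]\subseteq V$, and put $g_{n+1}(y_i)=t_i$. For all other $y$, put $g_{n+1}(y)=g_n(y)^\frown0$. Then $g(y)=\bigcup_ng_n(y)$ is Borel and satisfies (2). It satisfies (1) because every degree contains a real beginning with $0^n1$, for each $n$.
\end{proof}

\begin{Claim}\label{Yz}
For each real $z$, the set $Y_z$ of all $\vec c\in\R^\omega$ whose range equals $g[d]$ for some degree $d$ above $z$ is comeager.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{Yz}]
The set $Y_z$ is analytic. So it suffices to show that it meets $O\cap\bigcap_nV_n$ whenever $O$ is nonempty open and each $V_n$ is dense open. Let $d$ compute $z$ and codes for the $V_n$. We build an injective enumeration of $d$ by finite extensions. By (1), we can start with a nonempty $\vec y$ such that all sequences beginning with $g(\vec y)$ are in $O$. Given $\vec y$ of length $k$, property (2) puts $g(\vec y)$ in the projection of $V_n$ to $\R^k$. By (1), there is then an injective extension $\vec y\,'$ such that all sequences beginning with $g(\vec y\,')$ are in $V_n$. Alternate these steps with steps which add the next element of $d$.
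\end{proof}

Suppose that some set lacks the Baire property. After restricting to a basic open set, we obtain a set $A$ such that $A$ and $\R\setminus A$ are both nonmeager in every nonempty open set.

Fix $z$ and dense open sets $V_n$ with $\bigcap_nV_n\subseteq Y_z$. Call a finite sequence $\vec c$ from $A$ \emph{good} if all the sections $(V_n)_{\vec c}$ are dense. If $\vec c$ is good, then $\vec c\,^\frown c$ is good for a dense set of $c\in A$. Hence, for any $n$, a good sequence has a good extension all of whose continuations lie in $V_n$. It follows that $A^\omega$ meets $Y_z$.

Thus cofinally many degrees $d$ satisfy $g[d]\subseteq A$. By symmetry, cofinally many satisfy $g[d]\cap A=\emptyset$. This contradicts $\TD$.
\end{proof}

\begin{Thm}[Theorem~\ref{second}]\label{sTD}
Every cofinal set of reals contains $[P]$ for some pointed tree $P$.
\end{Thm}

The converse implication, from $\sTD$ to $\TD$, is immediate, since a pointed tree has branches of every degree above its own.

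\begin{proof}[Proof of Theorem~\ref{sTD}]
For a countable Turing ideal $I$, let $\mathbb{Q}_I$ be the set of pointed trees in $I$. Call $N\subseteq\R$ \emph{$I$-nowhere dense} if every $P\in\mathbb{Q}_I$ has a subtree $Q\in\mathbb{Q}_I$ with $[Q]\cap N=\emptyset$. A countable union of such sets is \emph{$I$-meager}. By compactness, $[P]$ is not $I$-meager for any $P\in\mathbb{Q}_I$. So by Lemma~\ref{pointed}(2), no cone with base in $I$ is $I$-meager.

\begin{Claim}\label{local}
If $A$ is not $I$-meager, then $[P]\setminus A$ is $I$-meager for some $P\in\mathbb{Q}_I$.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{local}]
The sets $[P]$ for $P\in\mathbb{Q}_I$ generate a topology $\tau$. It is Polish, because it arises from the usual topology by making countably many closed sets open \cite[13.2, 13.3]{Kechris}. Let $X$ be the $\tau$-closed set of points all of whose $\tau$-neighborhoods contain $[Q]$ for some $Q\in\mathbb{Q}_I$.

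The complement of $X$ is a countable union of sets $[P_1]\cap\dots\cap[P_k]$ which contain no such $[Q]$. These sets are closed in the usual topology, so they are $I$-nowhere dense. Hence $\R\setminus X$ is $I$-meager, and $X$ meets $[P]$ for every $P\in\mathbb{Q}_I$. It follows from the definition of $X$ that every nowhere dense subset of $(X,\tau)$ is $I$-nowhere dense.

So $A\cap X$ is nonmeager in $(X,\tau)$. By Lemma~\ref{BP}, it is comeager in $O\cap X$ for some $\tau$-open $O$ which meets $X$. Any $P\in\mathbb{Q}_I$ with $[P]\subseteq O$ works.
\end{proof}

\begin{Claim}\label{saturation}
The closure of an $I$-meager set under Turing equivalence is $I$-meager.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{saturation}]
Let $N$ be $I$-nowhere dense, fix $i,j$, and let $G$ be the $\Pi^0_2$ set of all $x$ such that $y=\Phi_i^x$ is total and $\Phi_j^y=x$. It suffices to show that $N'=\{x\in G\mid\Phi_i^x\in N\}$ is $I$-nowhere dense.

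Let $P\in\mathbb{Q}_I$. If $G\cap[P]$ is not dense in $[P]$, restrict $P$ to a suitable node. Otherwise take $Q\subseteq P$ in $\mathbb{Q}_I$ with $[Q]\subseteq G$. Then $\Phi_i$ maps $[Q]$ homeomorphically onto $[R]$ for a perfect tree $R\le_TQ$. Every branch of $R$ computes a branch of $Q$, hence $Q$, hence $R$. So $R\in\mathbb{Q}_I$. Take $R'\subseteq R$ in $\mathbb{Q}_I$ with $[R']\cap N=\emptyset$. By the same argument, $\Phi_j$ maps $[R']$ onto $[Q']$ for some $Q'\subseteq Q$ in $\mathbb{Q}_I$, and $[Q']\cap N'=\emptyset$.
\end{proof}

Suppose that $A$ is a counterexample to the theorem. By Lemma~\ref{pointed}(2), $[P]\setminus A$ is cofinal for every pointed $P$. By $\TD$, the closure of any cofinal set under Turing equivalence contains a cone. By $\DC_\R$, there is a countable Turing ideal $I$ which contains a base of such a cone for $A$, and one for $[P]\setminus A$ for each $P\in\mathbb{Q}_I$. By Claim~\ref{saturation}, neither $A$ nor any of these sets $[P]\setminus A$ is $I$-meager. This contradicts Claim~\ref{local}.
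\end{proof}

We will always apply Theorem~\ref{sTD} in the following form:

\begin{Cor}\label{section}
If $C$ is cofinal, then there are a continuous $r\colon\R\to C$ and arbitrarily large $i$ such that $\{i\}(r(y))=y$ for all reals $y$.
\end{Cor}

\begin{proof}
Let $P$ be pointed with $[P]\subseteq C$. By the Baire category theorem, some set $\{x\mid\Phi_j^x=P\}$ is somewhere dense in $[P]$. By Lemma~\ref{pointed}, it contains $[Q]$ for a perfect $Q\subseteq P$ with $Q\le_TP$. Let $r$ be the canonical homeomorphism from $\R$ onto $[Q]$. From $r(y)$ one uniformly computes $P$, then $Q$, and then $y$.
\end{proof}

\section{$\TD$ and a coding lemma}\label{sec:coding}

\emph{From here until Theorem~\ref{MW-ADR}, we assume $\ZF$+$\DC$+$\TD$+$\Unif$.}

In this section, we show that several collections are small. The method, which combines jump inversion with a pointed tree, is the one used for regularity properties in \cite{PWY}.

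Let $\pi$ be an ordinal map. A set of reals $A$ is \emph{$\pi$-continuous} if $\pi(y_n)\to\pi(y)$ implies that $y_n\in A\iff y\in A$ for all large $n$.

\begin{Lem}\label{pi-continuous}
For every ordinal map $\pi$, the collection of $\pi$-continuous sets is small.
\end{Lem}

\begin{proof}
By Lemma~\ref{ordinal map} and $\Unif$, choose for each $z$ a continuous injection $E_z\colon\R\to\R$ such that $y\mapsto\pi\bigl(\{i\}(z\oplus E_z(y))\bigr)$ is continuous for every $i$. Let $(F_y\mid y\in\R)$ list the continuous functions from $\R$ to $\wp(\omega)$. Define $\Psi(z\oplus E_z(y))=F_y(y)$, and let $\Psi$ take the value $\emptyset$ elsewhere.

Let $A$ be $\pi$-continuous. For each $z$, the function $y'\mapsto\tr_A(z\oplus E_z(y'))$ is continuous, so it is $F_y$ for some $y$. Then $x=z\oplus E_z(y)$ satisfies $\Psi(x)=\tr_A(x)$. Hence this equation holds on a cofinal set. For $r$ and $i$ as in Corollary~\ref{section}, we get $A=\{y\mid i\in\Psi(r(y))\}$. So $A$ is determined by the pair $(r,i)$.
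\end{proof}

\begin{Cor}\label{coding}
${}$
\begin{enumerate}
\item Every well-orderable collection of sets of reals is small.
\item If $Z$ is small and well-orderable, then $\wp(Z)$ is small.
\item If $Z$ is small and well-orderable, then the set of measures on $Z$ is small.
\end{enumerate}
\end{Cor}

\begin{proof}
For (1), let $\pi(y)$ be the set of members of the collection which contain $y$. Each member is $\pi$-continuous. For (2), let $\pi\colon\R\to Z$ be onto. Each set $\pi^{-1}[X]$ is $\pi$-continuous.

For (3), let $\zeta\colon\R\to\wp(Z)$ be onto. We check that $\zeta^{-1}[\mu]$ is $\zeta$-continuous for every measure $\mu$. If $X_n\to X$ pointwise, then no point lies in infinitely many of the sets $X_n\triangle X$. So only finitely many of them are in $\mu$.
\end{proof}

\section{$\TD$ and a version of Wadge's Lemma}\label{sec:wadge}

In this section, we prove the following theorem, which under $\AD$ would follow from Wadge's Lemma:

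\begin{Thm}\label{wadge}
Let $\Gamma$ be a boldface pointclass closed under countable intersections. If $\Gamma$ is not small, then every set of reals is in $\Gamma$.
\end{Thm}

Fix such a $\Gamma$ which is not small. We first show that traces of sets in $\Gamma$ compute fast functions.

\begin{Lem}\label{escape}
For every $K\colon\R\to\omega^\omega$ there is an $H\in\Gamma$ such that for a cone of $z$, $\tr_H(z)$ computes a function $f$ with $f(n)>K(z)(n)$ for infinitely many $n$.
\end{Lem}

\begin{proof}
Let $G\in\Gamma$. Then $G^\omega\in\Gamma$. For $\vec y\in\R^\omega$, let $j(\vec y)$ be the least $m$ with $y_m\notin G$, and $0$ if there is none. The function $f_z(n)=j(\{n\}(z))$ is computable from $\tr_{G^\omega}(z)$. Indeed, we first ask whether $\{n\}(z)\in G^\omega$, and if not, we test its entries one by one, using constant sequences.

Suppose that $H=G^\omega$ is not as required. Then for some $l$, the set of $z$ with $f_z(n)\le K(z)(n)$ for all $n\ge l$ is cofinal. Take $r$ and $i\ge l$ as in Corollary~\ref{section}, and put $b(\vec y)=K(r(\vec y))(i)$. Then $j(\vec y)\le b(\vec y)$ for every $\vec y$.

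For $s\in\R^{<\omega}$, let $G_s$ be the set of all entries of sequences $\vec y\supseteq s$ with $b(\vec y)<\lh(s)$. If $s\in G^{<\omega}$, then $G_s\subseteq G$, because $j\le b$. Moreover, $G_s=G$ for some $s\in G^{<\omega}$. Otherwise we could choose $y_m\in G\setminus G_{\vec y\uh m}$ for all $m$, which is absurd for $m=b(\vec y)+1$.

So $G$ is determined by the triple $(r,i,s)$. Since $\Gamma$ is not small, this cannot happen for every $G\in\Gamma$.
\end{proof}

The next lemma is a join theorem in the style of Posner and Robinson~\cite{PR}. Slaman and Steel~\cite{SS} used such theorems to compare functions on cones.

\begin{Lem}\label{join}
For every set of reals $B$ there are an $H\in\Gamma$ and a continuous $r\colon\R\to\R$ such that $B$ is a countable union of sets of the form $N\cap L_1\cap\dots\cap L_k$. Here $N$ is clopen, and each $L_j$ is a set of the form $\{y\mid\{i\}(r(y))\in H\}$ or the complement of one.
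\end{Lem}

\begin{proof}
For each $z$, use $\Unif$ to choose a real $c_z$ and a partition of $\omega$ into finite intervals such that $c\mapsto\tr_B(z\oplus c)$ is continuous on the set $G_z$ of reals which agree with $c_z$ on infinitely many of the intervals. Let $K(z)(n)$ be least such that $(n,K(z)(n)]$ contains two of the intervals. Let $H$ be given by Lemma~\ref{escape}.

Let $z$ be in the cone, with witness $f\le_T\tr_H(z)$. We may assume that $f$ is strictly increasing and $f(n)>n$. Let $S=\{0,f(0),f(f(0)),\dots\}$. If $f(n)>K(z)(n)$, then $(n,K(z)(n)]$ contains at most one point of $S$. So $S$ misses infinitely many of the intervals.

By continuity, there is a real $p$ with $\tr_B(z\oplus c)\le_Tp\oplus c$ for all $c\in G_z$. Let $c$ agree with $c_z$ outside $S$ and list the bits of $p$ along $S$. Then $c\in G_z$. For $x=z\oplus c$, the trace $\tr_H(x)$ computes $\tr_H(z)$ and hence $S$, so
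\[
\tr_B(x)\le_Tx\oplus\tr_H(x).
\]
A single reduction witnesses this on a cofinal set. For $r$ as in Corollary~\ref{section}, a single algorithm therefore decides whether $y\in B$ from the oracle $r(y)\oplus\tr_H(r(y))$. Each accepting computation uses finitely many bits of the oracle, which gives the desired form.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{wadge}]
Let $A$ be a set of reals. For each $z$, choose disjoint open sets $V^0_n,V^1_n\subseteq\R^\omega$ ($n<\omega$) such that each $V_n=V_n^0\cup V_n^1$ is dense, and
\[
n\in\tr_A(z\oplus\vec c)\iff\vec c\in V_n^1\qquad\text{for all $n$ and all }\vec c\in\textstyle\bigcap_mV_m.
\]
Call $D\subseteq\R$ \emph{$z$-generic} if every injective $k$-tuple from $D$ lies in every dense open subset of $\R^k$ which is arithmetic in $z$ and the code of $(V_n^0,V_n^1\mid n<\omega)$. For such a tuple $\vec c$, all the sections $(V_n)_{\vec c}$ are dense. If $D$ is countable and $z$-generic, then so is $D\cup\{c\}$ for comeager many $c$. Using $\Unif$, choose a countable dense $z$-generic set $D_z$ for each $z$. Apply Lemma~\ref{join} to
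\[
B=\{z\oplus c\mid c\notin D_z\}
\]
to get $H\in\Gamma$ and $r$. We show that $A$ is a continuous preimage of $H$. Let $z$ be any real which computes $r$.

\begin{Claim}\label{two colors}
There are an index $i$ and a countable $z$-generic set $D$ such that $\Phi_i^{z\oplus c}$ is total for all $c\in D$, and both $\{c\in D\mid\Phi_i^{z\oplus c}\in H\}$ and $\{c\in D\mid\Phi_i^{z\oplus c}\notin H\}$ are dense.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{two colors}]
Consider the sections at $z$ of the sets in Lemma~\ref{join}. The section of $B$ is comeager. So the section of one of the sets $N\cap L_1\cap\dots\cap L_k$ is comeager in a nonempty open set $O$, and it is disjoint from $D_z$. The section of $N$ contains $O$. Hence, for the section $L$ of some $L_j$, the set $D_z\setminus L$ is dense in some $[s]\subseteq O$.

Since $L$ is comeager in $[s]$, we can enlarge $D_z$ to a countable $z$-generic set $D'$ such that $D'\cap L$ is also dense in $[s]$. Put $D=\{c\mid s^\frown c\in D'\}$, which is again $z$-generic. As $z$ computes $r$, there is an $i$ such that $\{c\mid s^\frown c\in L\}$ is $\{c\mid\{i\}(z\oplus c)\in H\}$ or its complement.

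It remains to check totality. The real $\{i\}(z\oplus c)$ is nonzero for a dense set of $c$. So for each $n$, the open set of $c$ such that $\Phi_i^{z\oplus c}(n)$ converges is dense, and it contains $D$.
\end{proof}

We build distinct $c_0,c_1,\ldots\in D$ and basic clopen sets $\R^\omega=N_0\supseteq N_1\supseteq\cdots$ such that $N_n$ contains a sequence beginning with $(c_0,\dots,c_{n-1})$. At stage $n$, the section of $V_n$ at this tuple is dense. So we can take $N_{n+1}\subseteq N_n$ which still contains such a sequence and lies inside $V_n^0$ or $V_n^1$. By Claim~\ref{two colors}, we can then choose a new $c_n\in D$ compatible with $N_{n+1}$ such that $\Phi_i^{z\oplus c_n}\in H$ if and only if $N_{n+1}\subseteq V_n^1$.

The resulting $\vec c$ lies in every $N_n$. Hence $x=z\oplus\vec c$ has the following property:
\begin{equation}\label{reduction}
\text{for all $n$, \ $\Phi_i^{z\oplus c_n}$ is total, and }\ \{n\}(x)\in A\iff\Phi_i^{z\oplus c_n}\in H.
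\end{equation}
Since $z$ was arbitrary in a cone, there is an $i$ for which the set of $x=z\oplus\vec c$ satisfying \eqref{reduction} is cofinal. Corollary~\ref{section} gives a continuous $r'$ into this set and an $n$ with $\{n\}(r'(y))=y$ for all $y$. The map which sends $y$ to $\Phi_i^{z\oplus c_n}$, where $z\oplus\vec c=r'(y)$, is continuous and reduces $A$ to $H$.
\end{proof}

\section{$\TD$ and a fine normal measure on $\wp_{\omega_1}(\theta)$}\label{sec:measure}

In this section, we show that the projection of the club filter on $\wp_{\omega_1}(\R)$ to $\wp_{\omega_1}(\theta)$ is an ultrafilter. Under $\ADR$, this follows from a theorem of Solovay~\cite{Solovay}. We use the following form of Becker's method~\cite{Becker} of hiding a sequence of reals in one real by means of nested perfect sets (see also \cite[\S\,6]{IW}).

\begin{Lem}\label{ladder}
Let $\pi$ be an ordinal map. There are functions $D_k\colon\R\to\R$ ($k<\omega$) and $E\colon\Seq\to\R$ such that:
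\begin{enumerate}
\item $E(\vec u)$ has the form $u_0\oplus y$, and $D_k(E(\vec u))=u_k$ for all $k$, and
\item for all $i$ and $k$, the function $\vec u\mapsto\pi\bigl(D_k(\{i\}(E(\vec u)))\bigr)$ is continuous on $\Seq$.
\end{enumerate}
\end{Lem}

\begin{proof}
By recursion on $k$, using $\DC$, we choose continuous injections $h_s\colon\R\to\R$ for $s\in\R^k$, with pairwise disjoint ranges. Let $h_\emptyset$ be the identity. Given the $h_s$ for $s\in\R^k$, define $D_k(h_s(u\oplus y))=u$, and let $D_k$ be zero elsewhere.

For $s\in\R^k$ and $u\in\R$, Lemma~\ref{ordinal map} gives a perfect subset of $\{h_s(u\oplus y)\mid y\in\R\}$, of diameter at most $2^{-k}$, on which $\pi\circ D_k\circ\{i\}$ is continuous for every $i$. Using $\Unif$, choose a homeomorphism $h_{s^\frown u}$ from $\R$ onto such a set.

Let $E(\vec u)$ be the unique point of $\bigcap_kh_{\vec u\uh k}[\R]$. Then (1) is clear. The function $E$ is continuous and maps the sequences extending $s\in\R^{k+1}$ into $h_s[\R]$, which gives (2).
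\end{proof}

Let $\theta<\Theta$ be infinite and let $\pi\colon\R\to\theta$ be onto. For $X\subseteq\wp_{\omega_1}(\theta)$, put $X\in U_\theta$ if there is a countable set $\mathcal{F}$ of functions from $\R^{<\omega}$ to $\R$ such that $\pi[\sigma]\in X$ for every countable $\sigma\subseteq\R$ closed under $\mathcal{F}$. This is a fine, countably complete, proper filter. By $\Unif$, there are functions translating between any two surjections onto $\theta$. So $U_\theta$ does not depend on $\pi$, and hence it is ordinal definable.

\begin{Thm}\label{normal}
The filter $U_\theta$ is a fine normal measure on $\wp_{\omega_1}(\theta)$.
\end{Thm}

\begin{proof}
Apply Lemma~\ref{ladder} to $\pi$, and put
\[
a(x)=\{\pi(D_k(y))\mid k<\omega,\ y\le_Tx\},\qquad f_{i,k}(s)=D_k\bigl(\{i\}(E(s^\frown\vec0\,))\bigr).
\]
Suppose that $\sigma$ is countable and closed under all the $f_{i,k}$, and let $\vec u$ enumerate $\sigma$. Then $a(E(\vec u))=\pi[\sigma]$. The inclusion $\supseteq$ follows from Lemma~\ref{ladder}(1). For $\subseteq$, Lemma~\ref{ladder}(2) shows that $\pi(D_k(\{i\}(E(\vec u))))=\pi(f_{i,k}(\vec u\uh m))$ for all large $m$.

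Since $u_0\le_TE(\vec u)$ and $u_0$ can be any element of $\sigma$, we obtain:
\begin{itemize}
\item[$(*)$] if $a(x)\in X$ for all $x\ge_Tz$, then $\pi[\sigma]\in X$ for every countable $\sigma$ which contains $z$ and is closed under all the $f_{i,k}$.
\end{itemize}
The function $a$ is Turing invariant. So by $\TD$, $U_\theta$ is an ultrafilter, and $X\in U_\theta$ if and only if $a(x)\in X$ on a cone.

For normality, let $X_\xi\in U_\theta$ for all $\xi<\theta$. By $\Unif$, choose for each $y$ a base $f(y)$ of a cone on which $a(x)\in X_{\pi(y)}$. If $\sigma$ is closed under $f$ and all the $f_{i,k}$, then by $(*)$, $\pi[\sigma]$ lies in the diagonal intersection of the $X_\xi$.
\end{proof}

``Almost every $a$'' will refer to $U_\theta$. By normality, if almost every $a$ admits a finite sequence $p$ from $a$ with some property $R(a,p)$, then one $p$ satisfies $R(a,p)$ for almost every $a$. Also, almost every $a$ is closed under any given function from $\theta$ to $\theta^{<\omega}$.

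\section{$\TD$ and Suslin sets}\label{sec:suslin}

In this section, we prove the following:

\begin{Thm}\label{suslin}
The collection of Suslin sets is not small. Hence every set of reals is Suslin.
\end{Thm}

The second statement follows from the first by Theorem~\ref{wadge}. We begin with a substitute for scales, which plays the role of the strong $\infty$-Borel codes in \cite{IW}. Its proof adapts Woodin's argument with term relations and the Vop\v{e}nka algebra (see \cite[\S\,5]{IW}).

\begin{Lem}\label{norms}
Let $K\colon\R\to\R$. There are $\theta$ with $\omega\cdot2\le\theta<\Theta$ and functions $\varphi_\xi\colon\R\to\theta$ ($\xi<\theta$), with $\varphi_n(v)=v(n)$ and $\varphi_{\omega+n}(v)=K(v)(n)$, such that the following holds. For countable $a$ with $\omega\cdot2\subseteq a\subseteq\theta$, let
\[
X_a=\{f\in a^a\mid\text{for each finite $b\subseteq a$, some $v$ has $f(\xi)=\varphi_\xi(v)$ for all $\xi\in b$}\}.
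\]
Then almost every $a$ is \emph{correct}, i.e., $K(f\uh\omega)(n)=f(\omega+n)$ for all $f\in X_a$ and all $n$.
\end{Lem}

\begin{proof}
Consider pairs $(Y,k)$, where $Y\subseteq\omega^\omega$ is closed and $k\colon Y\to\R$ is continuous. By $\Unif$, there is a function $B$ which assigns to each pair a sequence of dense open subsets of $Y$ on whose intersection $K\circ k$ is continuous. In this proof, \emph{definable} means ordinal definable from $B$ and $K$.

The definable functions from $\R$ onto ordinals form a well-orderable collection. Identifying them with prewellorderings, we see from Corollary~\ref{coding}(1) that the collection is small. So its size and the ranges of its members are bounded below $\Theta$. Hence there are $\theta<\Theta$ and a definable sequence $(\varphi_\xi\mid\xi<\theta)$ of functions into $\theta$ which begins as required and includes all of them.

Write $\varphi(v)$ for the function $\xi\mapsto\varphi_\xi(v)$. Let $\mathbb{P}$ be the set of finite functions contained in some $\varphi(v)$. The space $X_a$ is closed in $a^a$, with basic open sets $[p]_a=\{f\in X_a\mid p\subseteq f\}$. For each $v$, we have $\varphi(v)\uh a\in X_a$ for almost every $a$.

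A bijection $\epsilon\colon\omega\to a$ identifies $X_a$ with a closed subset of $\omega^\omega$. So $B$ provides dense open sets $O_n^\epsilon\subseteq X_a$ such that $f\mapsto K(f\uh\omega)$ is continuous on $\bigcap_nO_n^\epsilon$. The bijections form a Polish space. For an injective $s\in a^{<\omega}$, put
\[
O^a_{s,n}=\bigcup\bigl\{[p]_a\bigm|\text{the set }\{\epsilon\supseteq s\mid[p]_a\subseteq O_n^\epsilon\}\text{ is nonmeager}\bigr\}.
\]
Since there are only countably many $p\subseteq a\times a$, this set is dense open in $X_a$.

\begin{Claim}\label{everything}
For almost every $a$, $O^a_{s,n}=X_a$ for all $s$ and $n$.
\end{Claim}

\begin{proof}[Proof of Claim~\ref{everything}]
By normality, it suffices to treat a fixed pair $(s,n)$. Let
\[
D=\{p\in\mathbb{P}\mid[p]_a\subseteq O^a_{s,n}\text{ for almost every }a\}.
\]
This set is definable, because $U_\theta$ is ordinal definable. Every $p_0\in\mathbb{P}$ has an extension in $D$. Indeed, for almost every $a$ the set $[p_0]_a$ is nonempty, so some $p\supseteq p_0$ satisfies $\emptyset\ne[p]_a\subseteq O^a_{s,n}$, and by normality one $p$ works almost everywhere.

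Next, every $\varphi(v)$ contains an element of $D$. Otherwise the exceptional reals form a nonempty definable set, which is $\varphi_\eta^{-1}[\{0\}]$ for some $\eta$. Then $\{(\eta,0)\}\in\mathbb{P}$ has no extension in $D$.

Let $p_v$ be the least element of $D$ contained in $\varphi(v)$. The function $v\mapsto p_v$ is definable and takes values in a definably well-ordered set. So there are $\xi<\theta$ and $q\colon\theta\to D$ with $p_v=q(\varphi_\xi(v))$ for all $v$. For almost every $a$, we have $\xi\in a$, and for all $\beta\in a$, both $q(\beta)\subseteq a\times a$ and $[q(\beta)]_a\subseteq O^a_{s,n}$.

Take such an $a$ and any $f\in X_a$, and let $p=q(f(\xi))$. Some $\varphi(v)$ agrees with $f$ on $\{\xi\}\cup\mathrm{dom}(p)$. Then $p=p_v\subseteq\varphi(v)$, so $p\subseteq f$. Hence $f\in O^a_{s,n}$.
\end{proof}

Let $a$ be as in Claim~\ref{everything}. For $f\in X_a$, the set $\{\epsilon\mid f\in O_n^\epsilon\}$ is nonmeager in every basic open set, so it is comeager. Thus every countable subset of $X_a$ is contained in $\bigcap_nO_n^\epsilon$ for a single $\epsilon$. Therefore $f\mapsto K(f\uh\omega)$ is continuous on all of $X_a$.

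Suppose that almost every $a$ fails to be correct. By this continuity and normality, there are $p\in\mathbb{P}$ and $n$ such that for almost every $a$, all $f\in[p]_a$ satisfy $K(f\uh\omega)(n)\ne f(\omega+n)$. Take $v$ with $p\subseteq\varphi(v)$. Then $f=\varphi(v)\uh a$ is a counterexample for almost every $a$.
\end{proof}

Let $K$ and $\theta$ be as in Lemma~\ref{norms}. By Corollary~\ref{coding}(2), fix a surjection $\zeta\colon\R\to\wp(\theta^{<\omega})$. Each $\vec u\in\Seq$ codes a tree on $\theta$, one level at a time:
\[
T(\vec u)=\{t\in\theta^{<\omega}\mid t\uh k\in\zeta(u_k)\text{ for all }k\le\lh(t)\}.
\]

\begin{Lem}\label{diagonal}
There are no $n<\omega$ and continuous $v\colon\Seq\to\R$ such that for all $\vec u\in\Seq$,
\[
T(\vec u)\text{ is ill-founded}\iff K(v(\vec u))(n)=1.
\]
\end{Lem}

\begin{proof}
Suppose that $n$ and $v$ have this property. Consider the following game. In round $k$, player I plays $\xi_k<\theta$, and player II answers with $u_k\in\R$ and $\beta_k<\theta$. Her answer is \emph{legal} if
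\begin{enumerate}
\item[(a)] $(\beta_0,\dots,\beta_{k-1})\in\zeta(u_k)$, and
\item[(b)] some $\vec u\,'\in\Seq$ extending $(u_0,\dots,u_k)$ satisfies $K(v(\vec u\,'))(n)=0$ and $\varphi_{\xi_j}(v(\vec u\,'))=\beta_j$ for all $j\le k$.
\end{enumerate}
Player II wins if she answers legally forever. As usual, a position has rank at most $\alpha$ if player I has a move after which every legal answer leads to a position of rank less than $\alpha$.

\smallskip
\noindent\textbf{Case 1}: The empty position has no rank.
\smallskip

Whatever player I does, player II can keep moving to positions without rank. Let $\pi$ and $\mathcal{F}$ witness that the set of correct $a$ is in $U_\theta$. By $\DC$ and bookkeeping, build an infinite legal run together with a countable set $\sigma$ closed under $\mathcal{F}$ such that
\[
\{\beta_k\mid k<\omega\}\subseteq\pi[\sigma]=\{\xi_k\mid k<\omega\}.
\]
Then $a=\pi[\sigma]$ is correct. By (b), the equations $f(\xi_k)=\beta_k$ define an element $f$ of $X_a$ with $f(\omega+n)=0$. By (b) and the continuity of $v$, we have $f\uh\omega=v(\vec u)$. So $K(v(\vec u))(n)=0$. But by (a), $(\beta_k\mid k<\omega)$ is a branch of $T(\vec u)$, a contradiction.

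\smallskip
\noindent\textbf{Case 2}: The empty position has a rank.
\smallskip

Player I has a winning strategy $\Sigma$, namely playing the least ordinal which lowers the rank. Choose $u_0,u_1,\ldots$ recursively so that $\zeta(u_k)$ is the set of all $t\in\theta^k$ such that the answers $(u_j,t(j))$, $j<k$, are legal against $\Sigma$. A branch of $T(\vec u)$ would defeat $\Sigma$. So $T(\vec u)$ is well-founded, and $K(v(\vec u))(n)=0$.

Now let player II answer the moves of $\Sigma$ with $u_k$ and $\beta_k=\varphi_{\xi_k}(v(\vec u))$. The sequence $\vec u$ itself witnesses (b), and (a) holds by induction and the choice of $u_k$. So she defeats $\Sigma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{suslin}]
Suppose that the Suslin sets form a small collection. Then we can list all $\omega$-sequences of Suslin sets as $(S^w_n\mid n<\omega)$ for $w\in\R$. Define $K\colon\R\to\R$ by
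\[
K(w)(n)=1\iff w\in S_n^w.
\]
Take $\theta$, $\zeta$, and $T$ as above, and apply Lemma~\ref{ladder} to the ordinal map $u\mapsto(u,\zeta(u))$. For a real $x$, put $\vec D(x)=(D_{k+1}(x)\mid k<\omega)$, and let $W(x)$ be the real whose $k$th bit is $D_{k+1}(x)(0)$. Let $C$ be the set of $x$ such that for all $n$,
\[
T\bigl(\vec D(\{n\}(x))\bigr)\text{ is ill-founded}\iff K(W(x))(n)=1.
\]

We claim that $C$ is cofinal. Fix $z$. For $w\in\R$, let $x_w=E(z,\bar w_0,\bar w_1,\dots)$, where $\bar w_k$ is the constant real with value $w(k)$. Then $z\le_Tx_w$ and $W(x_w)=w$. By Lemma~\ref{ladder}(2), the set $\{w\mid t\in\zeta(D_{k+1}(\{n\}(x_w)))\}$ is clopen for all $n$, $k$, and $t$. Hence
\[
S_n=\bigl\{w\bigm|T\bigl(\vec D(\{n\}(x_w))\bigr)\text{ is ill-founded}\bigr\}
\]
is the projection of a closed subset of $\R\times\theta^\omega$, so it is Suslin. Choose $w$ with $S_n=S_n^w$ for all $n$. Then $x_w\in C$.

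By Corollary~\ref{section}, there are a continuous $r\colon\R\to C$ and an $n$ with $\{n\}(r(y))=y$ for all $y$. Let $z$ compute $r$, and take $i$ with $\{i\}(z\oplus y)=r(z\oplus y)$ for all $y$. For $\vec u\in\Seq$, put
\[
x(\vec u)=r(E(z^\frown\vec u))=\{i\}(E(z^\frown\vec u)),\qquad v(\vec u)=W(x(\vec u)).
\]
By Lemma~\ref{ladder}(2), $v$ is continuous on $\Seq$. Also $x(\vec u)\in C$ and $\vec D(\{n\}(x(\vec u)))=\vec u$. So $n$ and $v$ contradict Lemma~\ref{diagonal}.
\end{proof}

\section{Equivalence between $\ADR$ and $\TD$+$\Unif$ assuming $\DC$}\label{sec:equiv}

In this section, we prove Theorem~\ref{main}. At this point $\AD$ could be obtained from Theorem~\ref{suslin} and the main theorem of \cite{Woodin}. We give a direct proof, by applying Theorem~\ref{wadge} once more.

\begin{Def}
Let $Z$ be a small well-orderable set. A \emph{system} on $Z$ consists of measures $\mu_s$ on $Z$ for $s\in2^{<\omega}$, and maps $p_{s^\frown b}\colon Z\to Z$ which push $\mu_{s^\frown b}$ forward to $\mu_s$. A \emph{thread} along a real $y$ is a sequence $(\alpha_n\mid n<\omega)$ with $p_{y\uh(n+1)}(\alpha_{n+1})=\alpha_n$ for all $n$.

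The \emph{tower set} of the system is the set of all $y$ such that for every choice of $X_n\in\mu_{y\uh n}$, there is a thread along $y$ with $\alpha_n\in X_n$ for all $n$.
\end{Def}

\begin{Lem}\label{tower closure}
The tower sets form a boldface pointclass closed under countable intersections.
\end{Lem}

\begin{proof}
A continuous $g\colon\R\to\R$ is induced by a monotone map $g^*$ on strings with $g^*(\emptyset)=\emptyset$ which adds at most one bit at each step. For the preimage under $g$, use the measures $\mu_{g^*(s)}$, with the identity map at the steps where $g^*$ adds nothing.

Now let $(\mu_s^j,p_s^j)$ be systems with tower sets $H_j$ ($j<\omega$). We may assume that they are all on one ordinal $\kappa<\Theta$. For $s$ of length $n$, let $\nu_s$ be the iterated product $\mu_s^0\times\dots\times\mu_s^n$, with $\mu_s^0$ as the outermost quantifier. Let $p_s$ delete the last coordinate and apply $p_s^j$ to the $j$th coordinate. This is a system on $\kappa^{<\omega}$. By considering cylinders, we see that its tower set is contained in each $H_j$.

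Conversely, let $y\in\bigcap_jH_j$ and $Y_n\in\nu_{y\uh n}$. By recursion on $j$, use $y\in H_j$ to choose a thread $(\alpha_n^j\mid n<\omega)$ of the $j$th system such that for all $n\ge j$, the section of $Y_n$ at $(\alpha_n^0,\dots,\alpha_n^j)$ has measure one for the product of the remaining factors. For $n=j$, this says that the tuple lies in $Y_n$. So the tuples $(\alpha_n^0,\dots,\alpha_n^n)$ form the required thread.
\end{proof}

Given $Z$, fix a well-order of $Z$ and, by Corollary~\ref{coding}(2), a surjection $\zeta\colon\R\to\wp(Z)$. For a measure $\mu$ on $Z$ and a real $x$, put
\[
X_\mu^x=\{\alpha\in Z\mid\alpha\in\zeta(u)\text{ whenever }u\le_Tx\text{ and }\zeta(u)\in\mu\}.
\]
This set is in $\mu$ and depends only on the degree of $x$. Each set in $\mu$ contains $X_\mu^x$ for a cone of $x$.

The next proof is Martin's argument~\cite{Martin70}, with the sets $X_\mu^x$ in place of a homogeneous tree.

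\begin{Lem}\label{tower det}
Every tower set is determined.
\end{Lem}

\begin{proof}
Let $H$ be the tower set of $(\mu_s,p_s)$. For a real $x$, let $\mathcal{G}^x$ be the following closed game. The players alternately play the bits of a real $y$. As soon as $y\uh n$ is complete, player I also plays some $\alpha_n\in X^x_{\mu_{y\uh n}}$, with $p_{y\uh n}(\alpha_n)=\alpha_{n-1}$ if $n>0$. He wins if he can always do so.

Suppose that player I wins $\mathcal{G}^x$ for every $x$. Forgetting the moves $\alpha_n$ in his canonical strategy gives a strategy in the game on $2$ which depends only on the degree of $x$. So it is a fixed strategy $\sigma$ on a cone. Let $y$ be a run following $\sigma$, and let $X_n\in\mu_{y\uh n}$. Take $x$ in the cone with $X^x_{\mu_{y\uh n}}\subseteq X_n$ for all $n$. The canonical strategy in $\mathcal{G}^x$ supplies a thread through the $X_n$. So $y\in H$, and $\sigma$ is winning for player I.

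Suppose instead that player II has a winning strategy $\tau$ in some $\mathcal{G}^x$. Let $s$ have odd length $n$. Each $\alpha_n\in Z$ determines $\alpha_{n-1},\dots,\alpha_0$ through the maps of the system. There is a set $Y_s\in\mu_s$ on which the resulting position is legal and the answer of $\tau$ is constant. Let player II play this answer at $s$. If a run $y$ of this strategy were in $H$, then a thread with $\alpha_n\in Y_{y\uh n}$ for all odd $n$ would give an infinite run following $\tau$. So the strategy is winning for player II.
\end{proof}

The following is the weak homogeneity theorem of Martin and Woodin~\cite{MW}. We give the proof in order to check that our hypotheses suffice. Let $T$ be a tree on $2\times\kappa$, and write $T_s=\{t\mid(s,t)\in T\}$. A \emph{tower over $y$} is a finite or infinite sequence $\mu_1,\mu_2,\ldots$ of measures on $\kappa^{<\omega}$ such that $T_{y\uh n}\in\mu_n$, and deleting the last entry pushes $\mu_{n+1}$ forward to $\mu_n$. An infinite tower is \emph{countably complete} if for every choice of $X_n\in\mu_n$, some $f\in\kappa^\omega$ satisfies $f\uh n\in X_n$ for all $n\ge1$.

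\begin{Lem}\label{weak hom}
Let $T$ be a tree on $2\times\kappa$, where $\omega\le\kappa<\Theta$. There is a countable set $\mathcal{M}$ of measures such that $y\in\mathrm{p}[T]$ if and only if there is a countably complete tower over $y$ consisting of measures in $\mathcal{M}$.
\end{Lem}

\begin{proof}
The direction from right to left holds for any $\mathcal{M}$. By Corollary~\ref{coding}(3), the measures on $\kappa^{<\omega}$ can be coded by reals. Let $\mathcal{M}_x$ be the countable set of those with a code recursive in $x$. For $f\colon\kappa^{<\omega}\to\kappa^+$, let $[f]_\mu$ be the rank of $f$ in the ultrapower by $\mu$, which is well-founded by $\DC$.

Round $n\ge1$ of the game $\mathcal{H}^x$ has three moves.
\begin{enumerate}
\item Player I extends his previous choices to a pair $(y\uh n,t_n)\in T$.
\item Player II plays $\mu_n\in\mathcal{M}_x$ so that $\mu_1,\dots,\mu_n$ is a tower over $y$.
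\item Player I plays an ordinal $[f_n]_{\mu_n}$ such that, if $n>1$, then $f_n(t)<f_{n-1}(t\uh(n-1))$ for $\mu_n$-almost every $t$.
\end{enumerate}
The last condition does not depend on the representatives. A player who cannot move loses, and player I wins every infinite run.

Suppose that player I wins $\mathcal{H}^x$ for every $x$. His canonical strategy $\Sigma^x$ depends only on the degree of $x$. We define moves $\mu_n$ which are legal against $\Sigma^x$ for a cone of $x$. Given $\mu_1,\dots,\mu_{n-1}$, let $(y^x\uh n,t_n^x)$ be the next pair played by $\Sigma^x$. The string $y^x\uh n$ is constant on a cone. Put
\[
\mu_n=\{X\subseteq\kappa^{<\omega}\mid t_n^x\in X\text{ for a cone of }x\}.
\]
This measure is in $\mathcal{M}_x$ on a cone, so it is a legal move on a cone. Fix one $x_0$ for which all these moves are legal, and choose representatives $f_n$ of the ordinals played by $\Sigma^{x_0}$. For a cone of $x$, we have $f_1(t_1^x)>f_2(t_2^x)>\cdots$, a contradiction.

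So player II has a winning strategy $\tau$ in some $\mathcal{H}^{z}$. Let $\mathcal{M}=\mathcal{M}_z$, with a fixed enumeration, and let $y\in\mathrm{p}[T]$. For a real $x$, let $W^x$ be the tree of pairs $((\mu_1,\dots,\mu_n),t)$ such that $\mu_1,\dots,\mu_n$ is a tower over $y$ from $\mathcal{M}$, $t\in\kappa^n$, and $t\uh k\in X^x_{\mu_k}$ for $1\le k\le n$.

If $W^x$ were well-founded, then player I could defeat $\tau$. He would follow a branch of $T$ above $y$, and let $f_n(t)$ be the rank of $((\mu_1,\dots,\mu_n),t)$ in $W^x$. This rank is below $\kappa^+$ and is defined for $\mu_n$-almost every $t$.

So every $W^x$ is ill-founded. The tower in its leftmost branch depends only on the degree of $x$, so it is a fixed tower $(\mu_n\mid n\ge1)$ on a cone. Given $X_n\in\mu_n$, take $x$ in this cone with $X^x_{\mu_n}\subseteq X_n$ for all $n$. The leftmost branch of $W^x$ gives an $f$ with $f\uh n\in X_n$ for all $n\ge1$. Hence the tower is countably complete.
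\end{proof}

\begin{Thm}\label{AD}
Every set of reals is a tower set. Hence $\AD$ holds.
\end{Thm}

\begin{proof}
Let $\mathrm{p}[T]$ be a Suslin set, and let $\mathcal{M}=\{\nu_k\mid k<\omega\}$ be as in Lemma~\ref{weak hom}. We read a string $0^{k_1}10^{k_2}1\cdots$ as the sequence $\nu_{k_1},\nu_{k_2},\ldots$. For a finite string $s$, take the longest initial segment $\nu_{k_1},\dots,\nu_{k_n}$ of the sequence read from $s$ in which each $\nu_{k_j}$ concentrates on $\kappa^j$ and projects to its predecessor. Let $\mu_s$ be its last term, or the measure concentrating on the empty sequence if $n=0$. Let $p_s$ delete the last entry if $n$ has just increased, and let it be the identity otherwise.

Let $H$ be the tower set of this system. Then
\[
y\in\mathrm{p}[T]\iff(\exists u\in H)\ u\text{ codes an infinite tower over }y,
\]
and the relation ``$u$ codes an infinite tower over $y$'' is Borel. So if the tower sets formed a small collection, then so would the Suslin sets, contrary to Theorem~\ref{suslin}.

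By Lemma~\ref{tower closure} and Theorem~\ref{wadge}, every set of reals is a tower set. By Lemma~\ref{tower det}, all games on $2$ are determined, and this is equivalent to $\AD$.
\end{proof}

We now drop the assumptions $\TD$ and $\Unif$. The step from $\AD$ to $\ADR$ is known:

\begin{Thm}[Martin, Woodin]\label{MW-ADR}
In $\ZF$+$\DC$+$\AD$, if every set of reals is Suslin, then $\ADR$ holds.
\end{Thm}

\begin{proof}
See \cite[Theorem~13.1]{Larson}.
\end{proof}

\begin{Thm}[Theorem~\ref{main}]\label{final}
In $\ZF$+$\DC$, the axiom $\ADR$ is equivalent to $\TD$+$\Unif$.
\end{Thm}

\begin{proof}
The axiom $\ADR$ implies $\AD$, and hence $\TD$ by \cite{Martin68}. It implies $\Unif$ by the determinacy of real games of length two. Conversely, assume $\TD$+$\Unif$. Every set of reals is Suslin by Theorem~\ref{suslin}, and $\AD$ holds by Theorem~\ref{AD}. So $\ADR$ holds by Theorem~\ref{MW-ADR}.
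\end{proof}

\section{Questions}

The main problem which remains is the conjecture itself:

\begin{Q}
Does $\TD$ imply $\AD$ in $\ZF$+$\DC$?
\end{Q}

By Theorems~\ref{main} and~\ref{second}, a counterexample must satisfy $\sTD$ and must contain a relation on the reals with no uniformization.

\begin{Q}
Does $\TD$+$\Unif$ imply $\ADR$ in $\ZF$ alone?
\end{Q}

The axiom $\Unif$ implies $\DC_\R$, but in Lemma~\ref{ladder} we used $\DC$ to choose a sequence of functions on the reals.

\end{document}
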